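\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathsf{P}}
\DeclareMathOperator{\pr}{price}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Leighton--Shor exponent for systems]{The Leighton--Shor exponent for linear systems driven by white noise in the plane}
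\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how small the supremum norm of a solution to an underdetermined linear system $\A^*\sigma=\xi$ in the plane can be, when $\xi$ is white noise cut off at wave number $L$. For the divergence equation the answer is $(\log L)^{3/4}$, the rate of the Leighton--Shor matching theorem.

We determine the exponent of $\log L$ for every homogeneous elliptic first-order operator $\A$ with constant coefficients. It depends only on the largest degree $D$ of a polynomial in the kernel of $\A$: it equals $\frac34$ if $D\le1$, and $1-\frac1{2(D+1)}$ otherwise. In particular, a perfectly plastic sheet needs a yield stress $(\log L)^{3/4+o(1)}$ to carry a white noise load. We also find the exponent for planar constraints of constant rank and arbitrary order. In every dimension, we show that the trivial bound $\log L$ can be improved exactly for cocancelling constraints.
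\end{abstract}

\maketitle

\section{Introduction}

The matching theorem of Leighton and Shor \cite{LS} can be read as a statement about the equation $\dv\sigma=\xi$ in two space dimensions. Let $\xi$ be white noise, and let $L$ be the ratio between the size of the system and the cut-off scale. The solution $\nabla\Delta^{-1}\xi$ is a logarithmically correlated field, and its maximum is of order $\log L$. The best solution, which depends nonlinearly on $\xi$, has a maximum of order $(\log L)^{3/4}$. The same exponent governs the waste in bin packing \cite{Shor} and the correlation length of the planar Random Field Ising Model \cite{DW}.

This article is about the corresponding problem for systems. Let $V\neq\{0\}$ and $W$ be Euclidean spaces, and let $\A=A_1\partial_1+A_2\partial_2$ with linear maps $A_i:V\to W$. We assume that $\A$ is \emph{elliptic}, meaning that $\A(q)=q_1A_1+q_2A_2$ is injective for all $q\in\R^2\setminus\{0\}$. Let $\xi_L$ be a $V$-valued white noise on the torus, restricted to wave vectors $0<|q|\le L$, see Section~\ref{sec:noise}. We study
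\begin{equation}\label{eq:S}
S_L(\A):=\min\big\{\|\sigma\|_\infty~\big|~\A^*\sigma=\xi_L\big\}
=\sup\Big\{\int\xi_L\cdot u~\Big|~u\text{ smooth},\ \int|\A u|\le1\Big\},
\end{equation}
where the equality is the Hahn--Banach theorem. The main example beyond $\A=\nabla$ is the symmetric gradient. In that case $\sigma$ is a stress field balancing the force $\xi_L$, and $S_L$ is the smallest yield stress for which a perfectly plastic sheet does not collapse under this force; see \cite{Temam} for limit analysis.

For $\A=\nabla$, the coarea formula reduces the supremum in \eqref{eq:S} to indicator functions. The upper bounds in \cite{LS,Talagrand,DW} then come from approximating the boundary curves on all scales. There is no such reduction for systems. Nor can one fall back on the gradient, since $\int|\A u|$ does not control $\int|\nabla u|$ in general, in particular not for the symmetric gradient \cite{Ornstein,CFM}. The scalar theory thus leaves all exponents between $\frac34$ and $1$ open, and we are not aware of an upper bound better than $\log L$ for any operator that fails to control the gradient.

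It turns out that the exponent is decided by
\[
D(\A):=\sup\big\{\deg u~\big|~u:\R^2\to V\text{ polynomial},\ \A u=0\big\}\in\{0,1,\dots,\infty\}.
\]
Our main result is the following.\footnote{We write $A\lesssim B$ if $A\le CB$ with a constant that depends only on the operator under consideration, and $A\sim B$ if also $B\lesssim A$. All statements are for sufficiently large $L$.}

\begin{theorem}\label{thm:main}
Let $\A$ be as above and $D=D(\A)$. If $D=\infty$, then $\E S_L(\A)\sim\log L$. If $D<\infty$, then
\begin{equation}\label{eq:main}
\frac{(\log L)^\gamma}{\log\log L}\lesssim\E S_L(\A)\lesssim(\log L)^\gamma(\log\log L)^2,
\qquad\gamma=\max\Big\{\frac34,\,1-\frac1{2(D+1)}\Big\}.
\end{equation}
For $D\ge1$ the lower bound holds without the factor $\log\log L$.
\end{theorem}

The kernel of the gradient consists of the constants, and that of the symmetric gradient of the infinitesimal rigid motions. Hence both have the exponent $\frac34$. This value is not universal, however. The symmetrized derivative of symmetric $r$-tensors, which is used as a regularizer in imaging \cite{Bredies}, has $D=r$; see Remark~\ref{rem:tensors}. So all the exponents $\frac56,\frac78,\frac9{10},\dots$ occur. For the Cauchy--Riemann operator we have $D=\infty$.

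The theorem identifies the exponent, but we do not determine the correct power of $\log\log L$, which is zero in the scalar case. The bounds \eqref{eq:main} also hold for $S_L$ itself with probability tending to one, see Remark~\ref{rem:concentration}.

\subsection{The noise}\label{sec:noise}
We work on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, with the measure of total mass one. Let $(g_q)_{q\in\Z^d\setminus\{0\}}$ be standard complex Gaussian vectors, $\E\,g_q\otimes\bar g_q=\mathrm{Id}$, that are independent except for the relation $g_{-q}=\bar g_q$. We consider the real fields
\[
\xi_L(x)=\sum_{0<|q|\le L}g_q\,e^{iq\cdot x}\in V,
\qquad
X^L(x)=\sum_{0<|q|\le L}|q|^{-\frac d2}g_q\,e^{iq\cdot x}\in W,
\]
where $g_q$ lies in the complexification of $V$ and of $W$, respectively. The second field is logarithmically correlated. For $d=2$ it plays the role of a primitive of white noise.

\subsection{Differential constraints of arbitrary order}
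In \eqref{eq:S}, the field $\mu=\A u$ is characterized by a differential constraint, and it is the constraint that our proof uses. Let $\B=\sum_{|\beta|=k}B_\beta\partial^\beta$, with $k\ge1$ and linear maps $B_\beta:W\to W'$, and let $\B(q)=\sum B_\beta q^\beta$ be its symbol. Define
\[
\Gamma_L(\B):=\sup\Big\{\int X^L\cdot\mu~\Big|~\mu\in C^\infty(\T^d;W),\ \B\mu=0,\ \int|\mu|\le1\Big\}.
\]
By duality, this is the uniform distance of $X^L$ from the range of $\B^*$. Following \cite{VS}, we call $\B$ \emph{cocancelling} if $\bigcap_q\ker\B(q)=\{0\}$. It has \emph{constant rank} if the rank of $\B(q)$ is the same for all $q\ne0$.

Let $\Sp$ denote the unit sphere of $W$. For $d=2$, the \emph{order of contact} of $\B$ is
\begin{equation}\label{eq:contact}
m(\B):=\sup_{\nu\in\Sp,\ |\omega|=1}\big(\text{order of vanishing of }s\mapsto\B(\omega+s\omega^\perp)\nu\text{ at }s=0\big).
\end{equation}
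We have $m(\B)\le k$ if $\B$ is cocancelling, and $m(\B)=\infty$ otherwise. If $m(\B)=0$, only constants satisfy the constraint, and $\Gamma_L=0$.

\begin{theorem}\label{thm:plane}
Let $d=2$, and let $\B$ have constant rank and order of contact $1\le m<\infty$. Then
\[
\frac{(\log L)^\gamma}{\log\log L}\lesssim\E\Gamma_L(\B)\lesssim(\log L)^\gamma(\log\log L)^2,
\qquad\gamma=1-\frac1{2\max\{m,2\}}.
\]
For $m\ge2$ the lower bound holds without the factor $\log\log L$.
\end{theorem}

This also covers incompressible materials, such as Bingham fluids.

\begin{corollary}\label{cor:bingham}
Let $\A$ be the symmetric gradient, and restrict the supremum in \eqref{eq:S} to divergence-free $u$. Then \eqref{eq:main} still holds with $\gamma=\frac34$.
\end{corollary}

In higher dimensions we do not identify the exponent, but we decide when it is less than one. No assumption on the rank is needed.

\begin{theorem}\label{thm:dichotomy}
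Let $d\ge2$ and let $\B$ have order $k$. If $\B$ is not cocancelling, then $\E\Gamma_L(\B)\sim\log L$. If $\B$ is cocancelling, then
\[
\E\Gamma_L(\B)\lesssim(\log L)^{1-\frac1{4k}}(\log\log L)^2.
\]
\end{theorem}

\subsection{Related literature}

\paragraph{\textit{The scalar problem.}}
The exponent $\frac34$ was found in \cite{Shor,LS}. A proof by a direct construction of the matching is given in \cite{CS}, and Talagrand derived the upper bound from generic chaining on ellipsoids \cite[Chapter 4]{Talagrand}. Ding and Wirth \cite{DW} obtained two-sided bounds for Gaussian noise summed over lattice sets and normalized by their perimeter. A geometrically linearized version is studied in \cite{OPW}. Our construction for Proposition~\ref{prop:lower}(iii) adapts the idea of tilting a curve scale by scale from \cite{Shor,LS}.

\medskip
\paragraph{\textit{Bounded solutions for deterministic data.}}
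Bourgain and Brezis \cite{BB03,BB07} constructed bounded solutions of the divergence equation and of Hodge systems with data in $L^d$. Van Schaftingen \cite{VS} characterized the operators for which the dual $L^1$-estimates hold. Since $\|\xi_L\|_2$ is of order $L$, these estimates do not help with \eqref{eq:S}. Theorem~\ref{thm:dichotomy} shows that the same algebraic condition is nevertheless the relevant one for random data. Theorem~\ref{thm:plane} shows that random data distinguish between the operators that satisfy it.

\medskip
\paragraph{\textit{Martingales and $L^1$-estimates.}}
We borrow several ideas from harmonic analysis. The analysis of a constrained $L^1$-martingale through the growth of its norm goes back to Janson \cite{Janson}, and was developed for Sobolev inequalities in \cite{ASW,Stolyarov}. Corrections that are chosen scale by scale, according to the direction reached on the coarser scales, appear in Uchiyama's construction \cite{Uchiyama}. Inverting the symbol along a frozen direction is the starting point of \cite{DPR}. Definition~\ref{def:price} is a form of Burkholder's method \cite{Burkholder}, and Riesz products were used to disprove $L^1$-estimates in \cite{KW}.

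\section{Strategy of proof}\label{sec:strategy}

By the Sudakov--Fernique inequality, $\E\Gamma_L$ is nondecreasing in $L$. We may therefore assume $L=2^n$, and write
\[
X^L=\sum_{j=0}^nX_j,\qquad X_j\text{ with spectrum in }I_j:=\{q\in\Z^d\mid2^{j-1}<|q|\le2^j\}.
\]
The $X_j$ are independent, and each has variance of order one. We use the same letter for a Fourier multiplier and for the associated operator. We write $v^\circ=v/|v|$, and let $0^\circ$ be a fixed unit vector.

Here is the heuristic behind Theorem~\ref{thm:plane}. The averages of $\mu$ on finer and finer scales around a random point form a martingale that is bounded in $L^1$. Suppose that on some scale the average points in the direction $\nu$. Modulating its length on the next scale does not increase $\int|\mu|$. The constraint, however, permits this only for wave vectors close to a zero of $\omega\mapsto\B(\omega)\nu$. A sector of opening $t$ contains a fraction $t$ of the variance of $X_j$. Using it therefore gains $\sqrt t$, and it displaces the zero by $t$. We will see that an $L^1$-bounded martingale can afford only about $t^{-p}$ such displacements, where $p=\max\{m,2\}$. With $n$ scales this leads to $t=n^{-1/p}$, and to a total gain of $n^{1-1/(2p)}$.

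\subsection{Deterministic ingredients}
We first make precise what a martingale can afford.

\begin{definition}[Price]\label{def:price}
Let $\Omega\subset\R^l$ be bounded and $c:\Omega\times\Omega\to[0,\infty)$. We let $\pr(c)$ be the infimum of all $B$ for which there are Borel functions $F:\Omega\to\R$ and $\Lambda:\Omega\to\R^l$ with $|F|,|\Lambda|\le B$ and
\begin{equation}\label{eq:price}
c(v,w)\le F(w)-F(v)-\Lambda(v)\cdot(w-v)\qquad\text{for all }v,w\in\Omega.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:martingale}
For every Borel function $c:\Sp\times\Sp\to[0,\infty)$ and every $W$-valued martingale $M_0,\dots,M_N$,
\[
\mathbf E\sum_{i<N}|M_{i+1}|\,c(M_i^\circ,M_{i+1}^\circ)\le4\pr(c)\,\mathbf E|M_N|.
\]
\end{lemma}

We identify a monic complex polynomial of degree $m$ with its vector of coefficients. For two such polynomials with roots $z_i$ and $z_i'$, let
\[
\Delta(P,P'):=\min_{\pi\text{ permutation}}\ \max_i|z_i-z'_{\pi(i)}|,
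\]
with $\Delta=0$ if $m=0$. Roots are only $\frac1m$-H\"older continuous in the coefficients, which suggests the price $t^{-2m}$ for moving them by $t$. The true price is much lower.

\begin{proposition}[Price of moving a root]\label{prop:roots}
Let $\Omega$ be a bounded set of monic polynomials of degree $m\ge1$. For $0<t\le2$,
\[
\pr\big(\mathbf 1_{\{\Delta\ge t\}}\big)\le C(m,\Omega)\,\varphi_m(t),\qquad
\varphi_m(t):=\begin{cases}t^{-2}&m=1,\\ t^{-2}\log\frac4t&m=2,\\ t^{-m}&m\ge3.\end{cases}
\]
\end{proposition}

Adding an element of the range of $\B^*$ to $X_j$ does not change its pairing with $\mu$. We use this freedom to make the noise small in a given direction $\nu$, at the expense of making it large in other directions.

\begin{definition}[Screening]\label{def:screening}
We say that $\B$ \emph{screens with exponent} $b\ge2$ if there are a Borel function $c:\Sp\times\Sp\to[0,\infty)$ and a constant $C_0\ge1$ with the following properties.
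\begin{enumerate}
\item[(a)] $\pr((c-s)_+)\le C_0\log^2\frac2s$ for $0<s\le1$.
\item[(b)] For every dyadic $\alpha\le\frac12$ and every $\nu\in\Sp$ there is a real multiplier
\[
T_{\alpha,\nu}(q)=\mathrm{Id}-R(q)\B(q^\circ),\qquad R(-q)=(-1)^kR(q),\quad|R(q)|\le\alpha^{-C_0}.
\]
The map $\nu\mapsto T_{\alpha,\nu}$ is Borel and takes at most $\alpha^{-C_0}$ values.
\item[(c)] For all $w\in\Sp$ and $2^j\ge\alpha^{-C_0}$,
\begin{equation}\label{eq:screening}
\Big(\sum_{q\in I_j}|q|^{-d}|T_{\alpha,\nu}(q)w|^2\Big)^{\frac12}\le C_0\,\alpha\big(1+\alpha^{-b}c(\nu,w)\big).
\end{equation}
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:screening}
\begin{enumerate}
\item[(i)] A cocancelling operator of order $k$ screens with exponent $4k$.
\item[(ii)] If $d=2$ and $1\le m=m(\B)<\infty$, then $\B$ screens with exponent $2\max\{m,2\}$.
\end{enumerate}
\end{proposition}

\subsection{Stochastic ingredients}
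For the upper bound we need one piece of information on the noise: at every point, the squared local sizes of the screened fields add up over the scales to at most $Cn$. This follows from a union bound over points, so that no chaining over the competitors $\mu$ is required.

\begin{proposition}\label{prop:upper}
If $\B$ screens with exponent $b$, then $\E\Gamma_L(\B)\lesssim n^{1-\frac1b}\log^2n$.
\end{proposition}

The lower bounds come from explicit competitors.

\begin{proposition}\label{prop:lower}
\begin{enumerate}
\item[(i)] If $\B$ is not cocancelling, then $\E\Gamma_L(\B)\gtrsim n$.
\item[(ii)] Under the assumptions of Theorem~\ref{thm:plane}, $\E\Gamma_L(\B)\gtrsim n^{1-\frac1{2m}}$.
\item[(iii)] Under the same assumptions, $\E\Gamma_L(\B)\gtrsim(n/\log n)^{\frac34}$.
\end{enumerate}
\end{proposition}

\section{Proof of the deterministic ingredients}

\begin{proof}[Proof of Lemma~\ref{lem:martingale}]
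Let $F,\Lambda,B$ be as in \eqref{eq:price}, and write $v=M_i$, $w=M_{i+1}$. Set $\beta=F(v^\circ)-\Lambda(v^\circ)\cdot v^\circ$, so that $|\beta|\le2B$. Multiplying \eqref{eq:price} by $|w|$ gives
\[
|w|\,c(v^\circ,w^\circ)\le|w|F(w^\circ)-\Lambda(v^\circ)\cdot w-\beta|w|.
\]
Let $\mathbf E_i$ be the conditional expectation at time $i$. Since $\mathbf E_iw=v$ and $\mathbf E_i|w|\ge|v|$, we obtain
\[
\mathbf E_i\,|w|\,c(v^\circ,w^\circ)\le\mathbf E_i\,|w|F(w^\circ)-|v|F(v^\circ)+2B\big(\mathbf E_i|w|-|v|\big).
\]
After taking expectations, the right-hand side telescopes to at most $4B\,\mathbf E|M_N|$.
\end{proof}

The price is monotone, subadditive and positively homogeneous in $c$. The choice $F(v)=|v|^2$, $\Lambda(v)=2v$ shows that $|v-w|^2$ has finite price on every bounded set. We also need to change variables. For a map $\Phi$, write $\Phi^*c(v,w)=c(\Phi(v),\Phi(w))$.

\begin{lemma}\label{lem:pullback}
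Let $\Omega\subset\R^l$ be bounded, and let $c$ be defined on a bounded set containing $\Phi(\Omega)$.
\begin{enumerate}
\item[(i)] If $\Phi\in C^2(\R^l;\R^{l'})$, then $\pr(\Phi^*c)\le C(\Phi,\Omega)\pr(c)$.
\item[(ii)] If $\Phi(v)=(\psi(v_i/\eta_i))_{i\le l}$ with $\psi\in C_c^\infty(\R)$ and $\eta_i>0$, then
\[
\pr(\Phi^*c)\le C(\psi,\Omega)\big(1+\max_i\eta_i^{-1}\big)\pr(c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R_\Phi(v,w)=\Phi(w)-\Phi(v)-\nabla\Phi(v)(w-v)$. If $F,\Lambda,B$ are admissible for $c$, then
\[
\Phi^*c(v,w)\le F(\Phi(w))-F(\Phi(v))-\Lambda(\Phi(v))\cdot\nabla\Phi(v)(w-v)+B|\mathcal R_\Phi(v,w)|.
\]
Hence
\[
\pr(\Phi^*c)\le\big(1+\sup_\Omega|\nabla\Phi|+\pr(|\mathcal R_\Phi|)\big)\pr(c).
\]
In case (i) we have $|\mathcal R_\Phi|\le C|v-w|^2$. In case (ii), consider one component $f=\psi(\cdot/\eta)$, and let $H$ solve $H''=|f''|$ with $H(0)=H'(0)=0$. By Taylor's formula, $|\mathcal R_f|\le\mathcal R_H$. Moreover $|H'|\le\int|f''|\le C/\eta$, and thus $|H|\le C/\eta$ on bounded sets. This shows $\pr(|\mathcal R_f|)\le C/\eta$.
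\end{proof}

The point of (ii) is that zooming in by a factor $\eta^{-1}$ costs $\eta^{-1}$ and not $\eta^{-2}$.

\begin{proof}[Proof of Proposition~\ref{prop:roots}]
We argue by induction on $m$, with constants depending on $m$ and $\Omega$. For $m=1$ we use $\mathbf 1_{\{\Delta\ge t\}}\le t^{-2}|P-P'|^2$. Let now $m\ge2$.

\medskip
\textit{Step 1 (Polynomials that split).}
Let $\mathcal K$ be the compact set of monic polynomials of degree $m$ whose roots have sum zero and largest modulus in $[\frac12,1]$. Each $Q\in\mathcal K$ has two distinct roots, so it is a product of two coprime monic polynomials of positive degree. At such a pair, multiplication has an invertible differential. By the inverse function theorem, the factorization extends smoothly to a neighborhood of $Q$.

We cover $\mathcal K$ by finitely many such neighborhoods and cut off the coefficients of the factors. This gives $\epsilon>0$ and finitely many globally defined smooth maps $\Phi_\iota$, with values in monic polynomials of degrees between $1$ and $m-1$, with the following property. If one of $Q,Q'$ lies in $\mathcal K$ and $|Q-Q'|<\epsilon$, then
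\[
\Delta(Q,Q')\le\max_\iota\Delta(\Phi_\iota(Q),\Phi_\iota(Q')).
\]
Thus, whenever one of $Q,Q'$ lies in $\mathcal K$ and $0<s\le2$,
\[
\mathbf 1_{\{\Delta(Q,Q')\ge s\}}\le c_s(Q,Q'):=\epsilon^{-2}|Q-Q'|^2+\sum_\iota\mathbf 1_{\{\Delta(\Phi_\iota(Q),\Phi_\iota(Q'))\ge s\}}.
\]
By the induction hypothesis and Lemma~\ref{lem:pullback}(i), $\pr(c_s)\lesssim\varphi_{m-1}(s)$ on every fixed bounded set.

\medskip
\textit{Step 2 (Centering and rescaling).}
For $P\in\Omega$, let $\bar z$ be the mean of its roots, and let
\[
Q(z)=P(z+\bar z)=z^m+\sum_{l=1}^ma_lz^{m-l}.
\]
Both $\bar z$ and $Q$ depend polynomially on $P$. Fix $\psi\in C_c^\infty(\R)$ with $\psi(s)=s$ for $|s|\le2^m$. Let $\Psi_\rho(Q)$ be the monic polynomial whose $l$-th coefficient is obtained by applying $\psi$ to the real and imaginary parts of $\rho^{-l}a_l$. If all roots of $Q$ have modulus at most $\rho$, then $\Psi_\rho(Q)(z)=\rho^{-m}Q(\rho z)$.

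Suppose that $\Delta(P,P')\ge t$ and $|\bar z-\bar z'|<\frac t2$, so that $\Delta(Q,Q')\ge\frac t2$. Let $\rho$ be the dyadic number for which the largest modulus of a root of $QQ'$ lies in $(\frac\rho2,\rho]$. Then $\frac t4\le\rho\le C$. One of $\Psi_\rho(Q),\Psi_\rho(Q')$ belongs to $\mathcal K$, and their $\Delta$-distance is at least $\frac t{2\rho}$. Therefore
\[
\mathbf 1_{\{\Delta(P,P')\ge t\}}\le4t^{-2}|\bar z-\bar z'|^2+\sum_{\substack{\rho\text{ dyadic}\\ t/4\le\rho\le C}}c_{t/(2\rho)}\big(\Psi_\rho(Q),\Psi_\rho(Q')\big).
\]

\medskip
\textit{Step 3 (Conclusion).}
The maps $\Psi_\rho$ take values in a fixed bounded set. Both parts of Lemma~\ref{lem:pullback} yield
\[
\pr\big(\mathbf 1_{\{\Delta\ge t\}}\big)\lesssim t^{-2}+\sum_{t/4\le\rho\le C}\rho^{-m}\varphi_{m-1}\Big(\frac t{2\rho}\Big).
\]
For $m=2$, each of the $O(\log\frac4t)$ terms is of order $t^{-2}$. For $m\ge3$, the terms are at most of order $t^{-m}\frac t\rho\log\frac{8\rho}t$, and their sum is $O(t^{-m})$.
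\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:screening}(i)]
Take $c(\nu,w)=|\nu-w|^2$, which satisfies (a). Given $\alpha$, let $\eta=\alpha^{2k}$. Let $\tilde\nu$ be the first point within distance $\eta$ of $\nu$ in a fixed, enumerated $\eta$-net of $\Sp$ of cardinality $O(\eta^{-\dim W})$. With $\rho(q)=|\B(q^\circ)\tilde\nu|$, define
\[
T_{\alpha,\nu}(q)w=w-\mathbf 1_{\{\rho(q)\ge\eta\}}\frac{\B(q^\circ)\tilde\nu\cdot\B(q^\circ)w}{\rho(q)^2}\,\tilde\nu.
\]
This satisfies (b). Since $T_{\alpha,\nu}\tilde\nu=\mathbf 1_{\{\rho<\eta\}}\tilde\nu$ and $|T_{\alpha,\nu}|\lesssim1/\max\{\rho,\eta\}$, we have
\begin{equation}\label{eq:T-general}
|T_{\alpha,\nu}(q)w|\lesssim\frac{\eta+|w-\nu|}{\max\{\rho(q),\eta\}}.
\end{equation}

We use the Remez inequality of \cite{BG}: for a polynomial $f$ of degree at most $k$, a ball $B\subset\R^d$ and a set $E\subset B$ of positive measure,
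\[
\sup_B|f|\le\big(4d|B|/|E|\big)^k\sup_E|f|.
\]
As $\B$ is cocancelling and $\Sp$ is compact, some component $f$ of $\B(\cdot)\tilde\nu$ satisfies $\sup_B|f|\gtrsim1$ on the centered ball $B$ of radius $1+\sqrt d$. Let $s\ge2^{-j}$. If $q\in I_j$ and $\rho(q)\le s$, then $|f|\lesssim s$ on the cube $2^{-j}(q+[0,1]^d)$. Taking for $E$ the union of these cubes, we find
\[
\sum_{q\in I_j,\ \rho(q)\le s}|q|^{-d}\lesssim s^{\frac1k}.
\]
For $2^j\ge\eta^{-1}$, a sum over dyadic $s\ge\eta$ gives $\sum_{q\in I_j}|q|^{-d}\max\{\rho,\eta\}^{-2}\lesssim\eta^{\frac1k-2}$. By \eqref{eq:T-general}, the left-hand side of \eqref{eq:screening} is therefore at most of order
\[
\alpha\big(1+\eta^{-1}|w-\nu|\big)\lesssim\alpha\big(1+\alpha^{-4k}c(\nu,w)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:screening}(ii)]
Let $p=\max\{m,2\}$.

\medskip
\textit{Step 1 (Charts).}
Fix $\nu_0\in\Sp$ and a unit vector $\omega_0$. By \eqref{eq:contact} there is $y\in W'$ such that the polynomials
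\[
f_\nu(s):=y\cdot\B(\omega_0+s\omega_0^\perp)\nu
\]
satisfy $f_{\nu_0}=s^{m_0}U_0$ with $m_0\le m$ and $U_0(0)\ne0$. Consider the map $(P,U)\mapsto PU$, where $P$ is monic of degree $m_0$ and $\deg U\le k-m_0$. Its differential at $(s^{m_0},U_0)$ is invertible. Hence there are a neighborhood $\mathcal U$ of $\nu_0$ and $0<s_0\le1$ such that
\[
f_\nu=P_\nu U_\nu,\qquad|U_\nu(s)|\gtrsim1\qquad\text{for }\nu\in\mathcal U,\ |s|<s_0.
\]
After shrinking $\mathcal U$, we may assume that $\nu\mapsto P_\nu$ and $\nu\mapsto U_\nu$ are smooth on all of $W$. We call these data a chart. The chart contains a vector $q$ if $q$ is a multiple of $\omega_0+s\omega_0^\perp$ for some $s=s(q)$ with $|s|<s_0$.

By compactness, there are finitely many charts and $\epsilon>0$ such that for all $\nu\in\Sp$ and $q\ne0$, one of them contains $q$ and has $\mathcal U\supset B_\epsilon(\nu)$. We fix such a chart for each pair $(\nu,\pm q)$.

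\medskip
\textit{Step 2 (The function $c$).}
Define a bounded metric on $\Sp$ by
\[
\delta(\nu,w):=|\nu-w|+\sum_{\text{charts}}\Delta(P_\nu,P_w),
\]
and let $c=\delta^p$. By Proposition~\ref{prop:roots} and Lemma~\ref{lem:pullback}(i), $\pr(\mathbf 1_{\{\delta\ge t\}})\lesssim t^{-p}\log\frac4t$ for $t\le1$. Property (a) follows from
\[
(c-s)_+\lesssim\sum_{\substack{t\text{ dyadic}\\ s^{1/p}/2\le t\le1}}t^p\,\mathbf 1_{\{\delta\ge t\}}.
\]

\medskip
\textit{Step 3 (The multiplier).}
Let $t=\alpha^2$, and fix a maximal $t$-separated subset of $(\Sp,\delta)$. It has at most $t^{-C}$ points, because $\nu$ and the roots of the $P_\nu$ range over a bounded subset of a Euclidean space. Let $\tilde\nu$ be its first point with $\delta(\nu,\tilde\nu)\le t$. In the chart of $(\tilde\nu,\pm q)$, put
\[
\rho(q)=\min\big\{1,\dist(s(q),\{P_{\tilde\nu}=0\})\big\},\qquad
T_{\alpha,\nu}(q)w=w-\mathbf 1_{\{\rho(q)\ge t\}}\frac{f_w(s(q))}{f_{\tilde\nu}(s(q))}\,\tilde\nu,
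\]
where complex roots are included. The quotient equals $y\cdot\B(q^\circ)w\,/\,y\cdot\B(q^\circ)\tilde\nu$, and $|f_{\tilde\nu}(s(q))|\gtrsim\rho(q)^m$. Thus (b) holds.

Let $\tilde\delta=\delta(\tilde\nu,w)$. We claim that for $\rho=\rho(q)\ge t$,
\begin{equation}\label{eq:T-plane}
|T_{\alpha,\nu}(q)w|\lesssim\frac{\tilde\delta}\rho+\Big(\frac{\tilde\delta}\rho\Big)^m.
\end{equation}
If $|w-\tilde\nu|\ge\epsilon$, this follows from $|T_{\alpha,\nu}|\lesssim\rho^{-m}$. Otherwise $w\in\mathcal U$, and pairing the roots of $P_w$ with those of $P_{\tilde\nu}$ gives
\[
\Big|\frac{f_w}{f_{\tilde\nu}}-1\Big|\le(1+C\tilde\delta)\Big(1+\frac{\tilde\delta}\rho\Big)^m-1.
\]
Together with $|w-\tilde\nu|\le\tilde\delta\lesssim1$ and $\rho\le1$, this proves \eqref{eq:T-plane}. Since $\tilde\delta\le\delta(\nu,w)+t$, we conclude that for all $q$,
\[
|T_{\alpha,\nu}(q)w|\lesssim\frac t{\max\{\rho(q),t\}}\Big(1+\frac{\delta(\nu,w)}t\Big)^m.
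\]

For $2^{-j}\le r<1$, the condition $\rho(q)\le r$ confines $q$ to boundedly many sectors of opening $O(r)$. These contain $O(r4^j)$ points of $I_j$. For $2^j\ge t^{-1}$, a sum over dyadic $r\ge t$ gives $\sum_{q\in I_j}|q|^{-2}\max\{\rho,t\}^{-2}\lesssim t^{-1}$. Hence the left-hand side of \eqref{eq:screening} is at most of order
\[
\sqrt t\,\big(1+t^{-p}\delta(\nu,w)^p\big)=\alpha\big(1+\alpha^{-2p}c(\nu,w)\big).\qedhere
\]
\end{proof}

Finally, the screening will be applied with a direction $\nu$ that depends on the position. The next lemma controls the resulting error.

\begin{lemma}[Localization]\label{lem:localization}
Let $\B\mu=0$, and let $\phi$ have spectrum in $I_j$. Let $\kappa$ satisfy $\|\nabla^a\kappa\|_1\lesssim r^{-a}$ for $1\le a\le k$, where $r\ge2^{-j}$. Then
\[
\|\kappa*(\B^*\phi\cdot\mu)\|_1\lesssim(2^jr)^{-1}\,2^{jk}\|\phi\|_\infty\|\mu\|_1.
\]
\end{lemma}

\begin{proof}
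For every $x$ we have $\int\B^*(\kappa(x-\cdot)\phi)\cdot\mu=0$. By Leibniz' rule, the left-hand side is therefore at most of order $\sum_{a=1}^k\|\nabla^a\kappa\|_1\|\nabla^{k-a}\phi\|_\infty\|\mu\|_1$. Bernstein's inequality $\|\nabla^l\phi\|_\infty\lesssim2^{jl}\|\phi\|_\infty$ gives the claim.
\end{proof}

\section{Proof of the stochastic ingredients}

\subsection{The upper bound}
We use three standard facts on Gaussian processes: Dudley's entropy bound, the Borell--TIS inequality and the Sudakov--Fernique inequality \cite[Theorems 1.3.3, 2.1.1 and 2.2.3]{AT}.

The first two have the following consequence. Let $Z_1,\dots,Z_h$ be jointly Gaussian, centered, stationary vector fields with spectrum in $\{|q|\le2^j\}$, each with covariance at most $\mathrm{Id}$ at a point. Let $Z^*$ be the maximum of all $|Z_l|$ over a ball of radius $2^{-j}K$, where $K\ge2$. For unit vectors $e,e'$, the standard deviation of $e\cdot Z_l(x)-e'\cdot Z_l(x')$ is at most $2^j|x-x'|+|e-e'|$. Therefore
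\begin{equation}\label{eq:gauss}
\E Z^*\lesssim\sqrt{\log(hK)},\qquad\mathbb P\{Z^*\ge\E Z^*+s\}\le e^{-s^2/2}.
\end{equation}
Since $X^{2^j}$ has variance $O(j)$, this gives in particular the trivial bound
\begin{equation}\label{eq:trivial}
\E\|X^{2^j}\|_\infty\lesssim j\qquad\text{for }j\ge1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix a dyadic $\alpha_*\sim(n^{-1}\log^2n)^{1/b}$, so that $\frac1n\le\alpha_*\le\frac12$. For $\alpha\ge1$ we set $T_{\alpha,\nu}=\mathrm{Id}$; after enlarging $C_0$, \eqref{eq:screening} holds for these $\alpha$ as well. Let $\mathcal T$ be the set of all $T_{\alpha,\nu}$ with dyadic $\alpha\ge\alpha_*$. It has at most $n^{C_0+1}$ elements. Choose an integer $\ell\sim\log n$ with
\[
K:=2^{\ell-2}\ge n^{2C_0+3}.
\]

\medskip
\textit{Step 1 (Separation of scales).}
By \eqref{eq:trivial}, the fields $X_j$ with $j<\ell$ contribute $O(\ell)$ to $\E\Gamma_L$. We split the remaining indices into $\ell$ residue classes modulo $\ell$, and fix one class $j_0<\dots<j_{N-1}$. Note that $N\ell\le n$.

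Let $r_i=2^{-j_i}K\le\frac14$. Let $\kappa_i$ be a smooth, even probability density supported in $B_{r_i}$, with $\|\nabla^a\kappa_i\|_1\lesssim r_i^{-a}$. For a competitor $\mu$, set
\[
\mu_N=\mu,\qquad\mu_i=\kappa_i*\mu_{i+1}.
\]
Since $2^{j_i}\sum_{l>i}r_l\le\frac12$, we have $\prod_{l>i}\hat\kappa_l\ge\cos\frac12\ge\frac12$ on $I_{j_i}$. By the Sudakov--Fernique inequality,
\begin{equation}\label{eq:class}
\E\sup_\mu\sum_{i<N}\int X_{j_i}\cdot\mu\le2\,\E\sup_\mu\sum_{i<N}\int X_{j_i}\cdot\mu_{i+1}.
\end{equation}
We will show that the right-hand side is $O(\alpha_*n)$. Summing over the classes then gives $\E\Gamma_L\lesssim\ell\alpha_*n\lesssim n^{1-1/b}\log^2n$, because $b\ge2$.

\medskip
\textit{Step 2 (The screened fields).}
For $T=\mathrm{Id}-R\,\B(q^\circ)\in\mathcal T$, let $Y_{i,T}=T^tX_{j_i}$. Then
\[
X_{j_i}=Y_{i,T}+\B^*\phi_{i,T},\qquad\hat\phi_{i,T}(q)=(-\sqrt{-1})^{-k}|q|^{-k-\frac d2}R(q)^tg_q\,\mathbf 1_{I_{j_i}}(q),
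\]
and $\phi_{i,T}$ is real by the parity of $R$. By \eqref{eq:gauss}, $\E\,2^{j_ik}\|\phi_{i,T}\|_\infty\lesssim n^{C_0+1/2}$. Hence, by the choice of $K$,
\begin{equation}\label{eq:error}
\mathcal E:=\frac1K\sum_{i<N}\sum_{T\in\mathcal T}2^{j_ik}\|\phi_{i,T}\|_\infty\qquad\text{satisfies}\qquad\E\mathcal E\lesssim1.
\end{equation}

The covariance of $Y_{i,T}(x)$ is $\Sigma_{i,T}=\sum_{q\in I_{j_i}}|q|^{-d}T(q)^tT(q)$. Thus $|\Sigma_{i,T}^{1/2}w|$ is the left-hand side of \eqref{eq:screening}. Using the pseudo-inverse, we write $Y_{i,T}=\Sigma_{i,T}^{1/2}Z_{i,T}$, where $Z_{i,T}(x)$ has covariance at most $\mathrm{Id}$. Let $\mathcal N$ be a $2^{-n}$-net of $\T^d$ with $O(2^{nd})$ points, and define
\[
G_i(x,r):=1+\max_{T\in\mathcal T}\sup_{B_r(x)}|Z_{i,T}|,\qquad
\mathcal G:=\max_{x\in\mathcal N}\sum_{i<N}G_i(x,4r_i)^2.
\]
By \eqref{eq:gauss}, $\E\exp(\frac18G_i(x,4r_i)^2)\le e^{C\ell}$. These variables are independent for different $i$. Therefore $\E e^{\mathcal G/8}\le|\mathcal N|e^{CN\ell}$, and Jensen's inequality yields
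\begin{equation}\label{eq:G}
\E\mathcal G\lesssim n.
\end{equation}

\medskip
\textit{Step 3 (A martingale).}
From now on the noise and the competitor $\mu$ are fixed. Let $x_0$ be uniform on $\T^d$, and let the steps $x_{i+1}-x_i$ be independent of it and of each other, with densities $\kappa_i$. We write $\mathbf E$ for the expectation over this walk. Each $x_i$ is uniform, and $M_i:=\mu_i(x_i)$ is a martingale with $\mathbf E|M_N|\le1$.

Let $G_i:=G_i(x_i,r_i)$, let $\alpha_i$ be the dyadic number in $[\alpha_*G_i,2\alpha_*G_i)$, and set
\[
T_i:=T_{\alpha_i,M_i^\circ}\in\mathcal T.
\]
So we screen less where the noise is unusually large. Since $T_i$ is a function of $x_i$, conditioning on $x_i$ gives
\[
\big|\mathbf E\,\B^*\phi_{i,T_i}(x_{i+1})\cdot M_{i+1}\big|\le\sum_{T\in\mathcal T}\|\kappa_i*(\B^*\phi_{i,T}\cdot\mu_{i+1})\|_1.
\]
By Lemma~\ref{lem:localization}, it follows that
\begin{equation}\label{eq:pathwise}
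\sum_{i<N}\int X_{j_i}\cdot\mu_{i+1}=\mathbf E\sum_{i<N}X_{j_i}(x_{i+1})\cdot M_{i+1}
\le\mathbf E\sum_{i<N}Y_{i,T_i}(x_{i+1})\cdot M_{i+1}+C\mathcal E.
\end{equation}

\medskip
\textit{Step 4 (Conclusion).}
Abbreviate $c_i=c(M_i^\circ,M_{i+1}^\circ)$. As $2^{j_i}\ge\alpha_*^{-C_0}$, we may use \eqref{eq:screening}:
\begin{align*}
|Y_{i,T_i}(x_{i+1})\cdot M_{i+1}|\le G_i\,|\Sigma_{i,T_i}^{1/2}M_{i+1}|
&\lesssim|M_{i+1}|\big(G_i\alpha_i+G_i\alpha_i^{1-b}c_i\big)\\
&\lesssim\alpha_*|M_{i+1}|\big(G_i^2+\alpha_*^{-b}(c_i-\alpha_*^b)_+\big).
\end{align*}
In the last step we used $G_i\ge1$ and $b\ge2$.

The point $x\in\mathcal N$ closest to $x_N$ satisfies $|x-x_i|\le3r_i$ for all $i$. Hence $\sum_iG_i^2\le\mathcal G$. Since $|M_i|$ is a submartingale and $G_i$ is a function of $x_i$,
\[
\mathbf E\sum_{i<N}|M_{i+1}|G_i^2\le\mathbf E\,|M_N|\sum_{i<N}G_i^2\le\mathcal G.
\]
By Lemma~\ref{lem:martingale} and Definition~\ref{def:screening}(a),
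\[
\alpha_*^{-b}\,\mathbf E\sum_{i<N}|M_{i+1}|(c_i-\alpha_*^b)_+\lesssim\alpha_*^{-b}\log^2n\lesssim n.
\]
Thus \eqref{eq:pathwise} is at most of order $\alpha_*(\mathcal G+n)+\mathcal E$, uniformly in $\mu$. By \eqref{eq:error} and \eqref{eq:G}, the right-hand side of \eqref{eq:class} is $O(\alpha_*n)$.
\end{proof}

\subsection{The lower bounds}
Recall the following consequence of Poisson summation. For $\chi\in C_c^\infty(\R^d)$ and an invertible matrix $A$, the multiplier $q\mapsto\chi(Aq)$ is bounded on $L^1(\T^d)$ and on $L^\infty(\T^d)$ by the $L^1(\R^d)$-norm of the inverse Fourier transform of $\chi$. In particular, the bound does not depend on $A$.

Given a unit vector $\omega$, write $q=q_\omega\omega+q'$ with $q'\perp\omega$. Our competitors are built from the following bounded functions.

\begin{lemma}\label{lem:block}
Let $\nu\in\Sp$ and $0<\alpha\le1$, with $2^j\alpha$ sufficiently large. There is a real random function $\zeta$, determined by $X_j$ and jointly stationary with it, such that $|\zeta|\le\frac12$, $\E\zeta=0$, and $\zeta$ has spectrum in
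\begin{equation}\label{eq:box}
\big\{0.6\cdot2^j\le|q_\omega|\le0.8\cdot2^j,\ |q'|\le0.2\cdot2^j\alpha\big\}.
\end{equation}
Moreover, for every real even multiplier $H$ with $\nu\cdot H(q)\nu\ge\frac14$ on \eqref{eq:box},
\begin{equation}\label{eq:gain}
\E\big[\zeta(x)\,\nu\cdot HX_j(x)\big]\gtrsim\alpha^{\frac{d-1}2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_j\ge0$ be an even cut-off supported in \eqref{eq:box}, obtained from a fixed nonzero smooth function by rotation and anisotropic dilation. Let $U=\chi_j(\nu\cdot X_j)$ and $\zeta=c\,\chi_j(\sgn U)$. A small constant $c>0$ ensures $|\zeta|\le\frac12$, and $\E\zeta=0$ by symmetry. Set $U'=\chi_j(\nu\cdot HX_j)$. By stationarity, the left-hand side of \eqref{eq:gain} equals
\[
c\,\E[U'\sgn U]=c\sqrt{\tfrac2\pi}\,\frac{\E\,UU'}{(\E U^2)^{1/2}}.
\]
Finally, $\E\,UU'=\sum_q|q|^{-d}\chi_j(q)^2\,\nu\cdot H(q)\nu\ge\frac14\E U^2$ and $\E U^2\sim\alpha^{d-1}$.
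\end{proof}

In parts (ii) and (iii) of Proposition~\ref{prop:lower}, we let $\PP(q)$ be the orthogonal projection onto $\ker\B(q)$. Since $\B$ has constant rank, $\PP$ is smooth away from the origin. It is even and homogeneous of degree zero, so it is a smooth function of the slope $s(q)=q\cdot\omega^\perp/q\cdot\omega$.

If $f$ is smooth and vanishes to order $a$ at zero, then
\begin{equation}\label{eq:slope}
\begin{gathered}
\text{the multiplier }f(s(q))\text{ has norm }O(\alpha^a)\text{ in }L^1\text{ and in }L^\infty\\
\text{on functions with spectrum in }\{2^{j-1}\le|q_\omega|\le2^j,\ |q'|\le2^j\alpha\}.
\end{gathered}
\end{equation}
Indeed, after rescaling this set to unit size the symbol becomes $f(\alpha y_2/y_1)$. All its derivatives are $O(\alpha^a)$ on a fixed neighborhood, and we may multiply it by a fixed cut-off.

\begin{proof}[Proof of Proposition~\ref{prop:lower}(i) and (ii)]
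Let $J=10\Z\cap[\frac n2,n]$. Given $\nu$, $\omega$ and $\alpha\ge\frac1n$, let $\zeta_j$, $j\in J$, be the functions of Lemma~\ref{lem:block}. Consider the Riesz product
\[
\Pi=\prod_{j\in J}(1+\zeta_j)=1+\sum_{j\in J}\zeta_j\Pi_j,\qquad\Pi_j=\prod_{i\in J,\,i<j}(1+\zeta_i).
\]
The spectrum of $\zeta_j\Pi_j$ lies in the set in \eqref{eq:slope}, and in particular avoids the origin. Hence the positive functions $\Pi_j$ and $\Pi$ have integral one, and $\|\zeta_j\Pi_j\|_1\le1$. Let $H$ be as in Lemma~\ref{lem:block} for all $j\in J$. By independence of the scales and $\E\zeta_j=0$,
\begin{equation}\label{eq:riesz}
\E\int\Pi\,\nu\cdot HX^L=\sum_{j\in J}\E\big[\zeta_j\,\nu\cdot HX_j\big]\gtrsim n\,\alpha^{\frac{d-1}2}.
\end{equation}

For (i), take $\nu\in\bigcap_q\ker\B(q)$, $\alpha=1$ and $H=\mathrm{Id}$. Then $\mu=\Pi\nu$ is a competitor, and \eqref{eq:riesz} is the claim.

For (ii), let $\nu$ and $\omega$ attain the supremum in \eqref{eq:contact}, and take $\alpha=n^{-1/m}$. By constant rank, $|(\mathrm{Id}-\PP(q))\nu|\lesssim|\B(q^\circ)\nu|$. So $(\mathrm{Id}-\PP)\nu$ vanishes to order $m$ in the slope. The field $\mu=\PP(\Pi\nu)$ satisfies $\B\mu=0$, and \eqref{eq:slope} gives
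\[
\|\mu\|_1\le1+\sum_{j\in J}\|(\mathrm{Id}-\PP)(\zeta_j\Pi_j\nu)\|_1\le1+Cn\alpha^m\lesssim1.
\]
By \eqref{eq:riesz} with $H=\PP$, we have $\E\int X^L\cdot\mu\gtrsim n\sqrt\alpha=n^{1-1/(2m)}$.
\end{proof}

For $m=1$ it is better to let the direction of $\mu$ follow the oscillations than to keep it fixed.

\begin{proof}[Proof of Proposition~\ref{prop:lower}(iii)]
Let $\ell=\lceil\log_2n\rceil$, $N=\lfloor n/\ell\rfloor$, $j_i=i\ell$ and $\alpha=N^{-1/2}$. Then $2^{-\ell}\le\alpha^2$, and $2^{j_1}\alpha\ge\sqrt n$ is large.

\medskip
\textit{Step 1 (One oscillation).}
Write $\omega_\theta=(\cos\theta,\sin\theta)$ and $\PP_\theta=\PP(\omega_\theta)$. Starting from a unit vector $e(0)$ in the range of $\PP_0$, solve
\[
e'=(\PP_\theta'\PP_\theta-\PP_\theta\PP_\theta')\,e\qquad\text{on }\R.
\]
This is parallel transport: $e(\theta)$ is a unit vector with $\PP_\theta e=e$ and $e'=\PP'_\theta e$, and $e',e''$ are bounded. Consequently,
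\[
\PP(\omega_\theta+s\omega_\theta^\perp)e(\theta)=e(\theta)+s\,e'(\theta)+O(s^2).
\]

Let $\zeta=\zeta_{i,\theta}$ be the function of Lemma~\ref{lem:block} for $j=j_i$, $\omega=\omega_\theta$ and $\nu=e(\theta)$. Let $\tilde\zeta$ be its image under the multiplier $s(q)$. By \eqref{eq:slope}, $|\tilde\zeta|\lesssim\alpha$ and
\[
\PP(\zeta e(\theta))=\zeta e(\theta)+\tilde\zeta e'(\theta)+O(\alpha^2),
\]
uniformly in $x$ and $\theta$. Let $\vartheta_{i,\theta}(x)$ be $\theta+\tilde\zeta/(1+\zeta)$, rounded down to $\alpha^2\Z$. Taylor's formula gives
\begin{equation}\label{eq:turn}
e(\theta)+\PP(\zeta_{i,\theta}e(\theta))=(1+\zeta_{i,\theta})\,e(\vartheta_{i,\theta})+O(\alpha^2).
\end{equation}

\medskip
\textit{Step 2 (Iteration).}
Fix an even Schwartz probability density $\kappa$ on $\R^2$ whose Fourier transform is supported in the unit ball. Let $\kappa_i\ge0$ be the periodic kernel with $\hat\kappa_i(q)=\hat\kappa(c_02^{-j_{i-1}}q)$. For a small constant $c_0>0$,
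\[
\lambda_i:=\prod_{i<l\le N}\hat\kappa_l\ge\tfrac12\qquad\text{on }I_{j_i}.
\]
We define fields $\mu_i$, and densities $b_{i,\theta}\ge0$ indexed by $\theta\in\alpha^2\Z$, of which finitely many are nonzero. Start from $\mu_0=e(0)$ and $b_{0,\theta}=\mathbf 1_{\{\theta=0\}}$. For $1\le i\le N$, let $a_{i,\theta}=\kappa_i*b_{i-1,\theta}$ and
\begin{align*}
\mu_i&=\kappa_i*\mu_{i-1}+\sum_\theta\PP\big(a_{i,\theta}\zeta_{i,\theta}e(\theta)\big),\\
b_{i,\theta'}&=\sum_\theta a_{i,\theta}(1+\zeta_{i,\theta})\mathbf 1_{\{\vartheta_{i,\theta}=\theta'\}}.
\end{align*}
Then $\B\mu_i=0$. The spectrum of $a_{i,\theta}$ lies in $\{|q|\le c_0^{-1}2^{j_i-\ell}\}$, so that of $a_{i,\theta}\zeta_{i,\theta}$ lies in $I_{j_i}$. In particular $\int a_{i,\theta}\zeta_{i,\theta}=0$, and by induction
\[
\sum_\theta\int a_{i,\theta}=\sum_\theta\int b_{i,\theta}=1.
\]

On functions with spectrum in $I_j$, the operator $\PP$ is the convolution with a kernel whose first absolute moment is $O(2^{-j})$. With Bernstein's inequality, this yields
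\[
\big\|\PP(a_{i,\theta}\zeta_{i,\theta}e(\theta))-a_{i,\theta}\PP(\zeta_{i,\theta}e(\theta))\big\|_1
\lesssim2^{-j_i}\|\nabla a_{i,\theta}\|_1\lesssim\alpha^2\|a_{i,\theta}\|_1.
\]
Combining this with \eqref{eq:turn}, we obtain
\[
\Big\|\mu_i-\sum_\theta b_{i,\theta}e(\theta)\Big\|_1\le\Big\|\mu_{i-1}-\sum_\theta b_{i-1,\theta}e(\theta)\Big\|_1+C\alpha^2.
\]
Hence $\|\mu_N\|_1\le1+CN\alpha^2\lesssim1$.

\medskip
\textit{Step 3 (The gain).}
Unfolding the recursion gives
\[
\int X^L\cdot\mu_N=\sum_{i=1}^N\sum_\theta\int a_{i,\theta}\,\zeta_{i,\theta}\,e(\theta)\cdot\lambda_i\PP X_{j_i}.
\]
The densities $a_{i,\theta}$ depend only on coarser scales, so they are independent of $X_{j_i}$. By \eqref{eq:gain} with $H=\lambda_i\PP$, each $i$ contributes at least $c\sqrt\alpha$ to the expectation. The total is at least $cN^{3/4}$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:plane} and \ref{thm:dichotomy}]
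In the cocancelling case, the upper bounds follow from Propositions~\ref{prop:screening} and \ref{prop:upper}. Otherwise we use $\Gamma_L\le\|X^L\|_\infty$ and \eqref{eq:trivial}. The lower bounds are given by Proposition~\ref{prop:lower}: part (i) for Theorem~\ref{thm:dichotomy}, part (ii) for $m\ge2$, and part (iii) for $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1 (Reduction to a constraint).}
With $Q(q)=\A(q)^t\A(q)$, define as in \cite{VS}
\[
\B(q):=\det Q(q)\,\mathrm{Id}-\A(q)\,\mathrm{adj}\,Q(q)\,\A(q)^t.
\]
This is $\det Q(q)$ times the orthogonal projection onto $(\A(q)V)^\perp$. Thus $\B$ is homogeneous and has constant rank. The fields $\A u$ are exactly the smooth solutions of $\B\mu=0$ with mean zero. By ellipticity,
\[
\E\Big(\int\xi_L\cdot u\Big)^2=\sum_{0<|q|\le L}|\hat u(q)|^2\sim\sum_{0<|q|\le L}|q|^{-2}|\A(q)\hat u(q)|^2=\E\Big(\int X^L\cdot\A u\Big)^2.
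\]
Subtracting the mean of $\mu$ at most doubles its $L^1$-norm. Therefore the Sudakov--Fernique inequality gives $\E S_L(\A)\sim\E\Gamma_L(\B)$.

\medskip
\textit{Step 2 (The order of contact is $D+1$).}
Fix $\omega$ and an integer $r\ge0$, and let $A=\A(\omega)$, $A'=\A(\omega^\perp)$. For $w\in W$, the function $\B(\omega+s\omega^\perp)w$ is $O(s^{r+1})$ if and only if there are $v_0,\dots,v_r\in V$ with
\[
w=(A+sA')(v_0+sv_1+\dots+s^rv_r)+O(s^{r+1}).
\]
Here we used that the point of $(A+sA')V$ closest to $w$ has a preimage that is smooth in $s$. The condition means that $w=Av_0$ and
\begin{equation}\label{eq:chain}
Av_i+A'v_{i-1}=0\qquad\text{for }1\le i\le r.
\end{equation}
In the coordinates $y_1=x\cdot\omega$, $y_2=x\cdot\omega^\perp$ we have $\A=A\partial_{y_1}+A'\partial_{y_2}$. So \eqref{eq:chain} says exactly that the homogeneous polynomial
\[
u=\sum_{i=0}^rv_i\frac{y_1^i\,y_2^{r-i}}{i!\,(r-i)!}
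\]
solves $\A u=0$. Since $A$ is injective, \eqref{eq:chain} also shows that $u\ne0$ if and only if $w\ne0$. The homogeneous parts of a polynomial solution are solutions themselves. Hence $m(\B)=D+1$, and the theorem follows from Theorems~\ref{thm:plane} and \ref{thm:dichotomy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bingham}]
Let $W$ be the space of trace-free symmetric $2\times2$ matrices, and let $\B(q)w=q\cdot wq$. The kernel of $\B(q)$ is spanned by $q\otimes q^\perp+q^\perp\otimes q$. So the mean-zero solutions of $\B\mu=0$ are exactly the symmetric gradients of divergence-free fields. As in Step 1 above, the restricted supremum is comparable in expectation to $\Gamma_L(\B)$. For $w\neq0$, the function $\omega_\theta\cdot w\omega_\theta=w_{11}\cos2\theta+w_{12}\sin2\theta$ has zeros, and they are simple. Thus $m(\B)=1$, and Theorem~\ref{thm:plane} applies.
\end{proof}

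\begin{remark}\label{rem:tensors}
Identify symmetric $r$-tensors with homogeneous polynomials of degree $r$ in $z\in\R^2$. The symbol of the symmetrized derivative is multiplication by $q\cdot z$. Its range consists of the homogeneous polynomials $w$ of degree $r+1$ with $w(q^\perp)=0$. The order of contact is therefore the largest possible multiplicity of a root of $w$, which is $r+1$. By Step 2 above, $D=r$.
\end{remark}

\begin{remark}\label{rem:concentration}
Both $S_L$ and $\Gamma_L$ are suprema of centered Gaussian variables with variance $O(\log L)$. By Gaussian concentration, they deviate from their means by $O(\sqrt{\log L})$. Since $\gamma\ge\frac34$, the ratios $S_L/\E S_L$ in Theorem~\ref{thm:main} and $\Gamma_L/\E\Gamma_L$ in Theorem~\ref{thm:plane} converge to one in probability.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AT} R.~J.~Adler and J.~E.~Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

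\bibitem{ASW} R.~Ayoush, D.~Stolyarov and M.~Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. \textbf{37} (2021), 1225--1246.

\bibitem{BB03} J.~Bourgain and H.~Brezis, \emph{On the equation $\operatorname{div}Y=f$ and application to control of phases}, J. Amer. Math. Soc. \textbf{16} (2003), 393--426.

\bibitem{BB07} J.~Bourgain and H.~Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. \textbf{9} (2007), 277--315.

\bibitem{Bredies} K.~Bredies, \emph{Symmetric tensor fields of bounded deformation}, Ann. Mat. Pura Appl. \textbf{192} (2013), 815--851.

\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.

\bibitem{Burkholder} D.~L.~Burkholder, \emph{Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. \textbf{12} (1984), 647--702.

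\bibitem{CS} E.~G.~Coffman and P.~W.~Shor, \emph{A simple proof of the $O(\sqrt n\log^{3/4}n)$ upright matching bound}, SIAM J. Discrete Math. \textbf{4} (1991), 48--57.

\bibitem{CFM} S.~Conti, D.~Faraco and F.~Maggi, \emph{A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions}, Arch. Ration. Mech. Anal. \textbf{175} (2005), 287--300.

\bibitem{DPR} G.~De~Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{DW} J.~Ding and M.~Wirth, \emph{Correlation length of the two-dimensional random field Ising model via greedy lattice animal}, Duke Math. J. \textbf{172} (2023), 1781--1811.

\bibitem{Janson} S.~Janson, \emph{Characterizations of $H^1$ by singular integral transforms on martingales and $\R^n$}, Math. Scand. \textbf{41} (1977), 140--152.

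\bibitem{KW} K.~Kazaniecki and M.~Wojciechowski, \emph{Ornstein's non-inequalities: Riesz product approach}, preprint, 2014.

\bibitem{LS} T.~Leighton and P.~Shor, \emph{Tight bounds for minimax grid matching with applications to the average case analysis of algorithms}, Combinatorica \textbf{9} (1989), 161--187.

\bibitem{Ornstein} D.~Ornstein, \emph{A non-inequality for differential operators in the $L_1$ norm}, Arch. Ration. Mech. Anal. \textbf{11} (1962), 40--49.

\bibitem{OPW} F.~Otto, M.~Palmieri and C.~Wagner, \emph{On minimizing curves in a Brownian potential}, preprint, 2025.

\bibitem{Shor} P.~W.~Shor, \emph{The average-case analysis of some on-line algorithms for bin packing}, Combinatorica \textbf{6} (1986), 179--200.

\bibitem{Stolyarov} D.~Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. \textbf{213} (2022), 844--889.

\bibitem{Talagrand} M.~Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes}, 2nd ed., Springer, 2021.

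\bibitem{Temam} R.~Temam, \emph{Mathematical Problems in Plasticity}, Gauthier-Villars, 1985.

\bibitem{Uchiyama} A.~Uchiyama, \emph{A constructive proof of the Fefferman--Stein decomposition of $\mathrm{BMO}(\R^n)$}, Acta Math. \textbf{148} (1982), 215--241.

\bibitem{VS} J.~Van~Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. \textbf{15} (2013), 877--921.

\end{thebibliography}

\end{document}
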